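\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{facts}[lemma]{Facts}
\newtheorem{comments}[lemma]{Comments}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Hyperelliptic curves without a convergent Schottky uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Omega/\Gamma$ be a compact Riemann surface, uniformized by a Schottky group $\Gamma$. The series and products over $\Gamma$ which express the functions and differentials on $X$ converge absolutely precisely when the limit set of $\Gamma$ has Hausdorff dimension less than $1$. We consider the question whether, for a hyperelliptic curve, this can always be achieved by a good choice of $\Gamma$.

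The answer is negative. For every sufficiently large $g$ we construct a hyperelliptic curve of genus $g$ such that every Schottky group uniformizing it has a limit set of dimension greater than $1$. These curves are nevertheless uniformized by classical Schottky groups.

The obstruction comes from the degree of the map $X\to\PP^1$. It forces a matrix of Poincar\'e series to have a large norm, whereas the Patterson--Sullivan measure bounds this norm from above.
\end{abstract}

\maketitle

\section{\rm Introduction and Summary}

By Koebe's retrosection theorem, every compact Riemann surface $X$ of genus $g\geq2$ is a quotient $\Omega/\Gamma$, where $\Gamma\subset PSL_2(\CC)$ is a Schottky group and $\Omega\subset\PP^1$ is its set of ordinary points. F.~Schottky (1887) and W.~Burnside (1892), \cite{Sch,Bu}, wrote the abelian integrals and the prime function of $X$ as series and products over $\Gamma$. These converge absolutely if and only if the Hausdorff dimension $\delta(\Gamma)$ of the limit set is less than $1$. This condition fails for some groups, even for classical ones \cite{Ak}.

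A given curve has, however, infinitely many Schottky uniformizations, and one asks whether at least one of them satisfies $\delta(\Gamma)<1$. For the background of this question and its role in the computation of finite gap solutions of soliton equations, see \cite[Chapter~5]{BBEIM} and \cite{Bo}. The answer is positive for real curves which are divided by their real points, since these are uniformized by Fuchsian groups of the second kind.

The hyperelliptic case is the one needed for the KdV and the nonlinear Schr\"odinger equation. It is also the case where a positive answer looks most plausible. Indeed, one can join the branch points in pairs by short arcs and use the corresponding group generated by involutions \cite{Ke}. Over a non-archimedean field such groups are called Whittaker groups, and the products over them always converge \cite{GP}. Our main result (Theorem~\ref{main}) is:

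\begin{quote}
{\it For every sufficiently large $g$ there is a hyperelliptic curve $X$ of genus $g$ over $\CC$ such that $\delta(\Gamma)>1$ for every Schottky group $\Gamma$ uniformizing $X$. Moreover, $X$ can be chosen to be uniformized by a classical Schottky group.}
\end{quote}

No compatibility of $\Gamma$ with the hyperelliptic involution is assumed. The second sentence shows that the convergence problem differs from the problem of classical uniformization. A positive answer to the convergence problem, for all curves, is announced in the preprint \cite{Ho}; the theorem contradicts that statement. We now describe the contents of the sections.

\medskip

{\it Section~\ref{S2}} collects what is needed on conformal densities, convex hulls and the Thurston metric.

In {\it Section~\ref{S3}} the curves are constructed. Two copies of a sphere, tiled by $2n^2$ squares, are joined by a tube in each square. At Weierstrass points of the resulting curve one attaches, with a small plumbing parameter $r$, copies of an elliptic curve which is not isomorphic to its complex conjugate. These copies are called {\it tails}.

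In {\it Section~\ref{S4}} it is shown that for small $r$, independently of $n$, the boundary of every tail lifts to a closed curve in any uniformization with $\delta(\Gamma)\leq 1$ (Proposition~\ref{compress}). Otherwise a limit argument produces the mirror image of a tail inside $X$.

One can then replace the tails by disks. This yields a subgroup $\Gamma_0\subset\Gamma$ and a symmetric matrix $G$, indexed by the squares, whose entries are Poincar\'e series for $\Gamma_0$. In {\it Section~\ref{S5}} the Patterson--Sullivan measure of $\Gamma$ is used to bound $\|G\|$ in terms of $r$ alone (Proposition~\ref{upper}).

In {\it Section~\ref{S6}} the map of degree two to the sphere is used to show that $\|G\|$ tends to infinity with $n$ (Proposition~\ref{lower}), and the theorem follows. The model for Sections~\ref{S5} and~\ref{S6} is Beardon's theorem \cite{Be} that a non-elementary group with a parabolic subgroup of rank two has exponent greater than $1$. In our situation there are no parabolic elements and nothing is known about the shape of $\Gamma$. The replacement for the cusp is found by a centre of mass argument in the manner of Hersch \cite{He}.

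\section{\rm Schottky groups and convex hulls}\label{S2}

\subsection{\rm Conformal densities}
We write $\PP=\PP(\CC)$ for the boundary of the hyperbolic space $\HH=\CC\times\RR_{>0}$, and $d$ for the distance in $\HH$. A point $p=(z,t)$ defines the {\it visual metric} $P(p,\zeta)|d\zeta|$ on $\PP$, where
\[P(p,\zeta)=\frac{2t}{|\zeta-z|^2+t^2}.\]
This is a round metric of curvature $1$. Its area measure, normalized to have mass $1$, is denoted by $\nu_p$. If $D=d(p,p')$ and $\theta$ is the angle at $p'$ between $p$ and $\zeta$, then
\begin{equation}\label{poisson}
\frac{P(p,\zeta)}{P(p',\zeta)}=\frac1{\cosh D-\sinh D\cos\theta}\in[e^{-D},e^D].
\end{equation}

Let $\Gamma$ be a non-elementary Kleinian group with limit set $\Lambda$, and put $\Omega=\PP\setminus\Lambda$. The exponent of convergence of the {\it Poincar\'e series} $\sum_{\gamma\in\Gamma}e^{-s\,d(p,\gamma p)}$ is denoted by $\delta(\Gamma)$. A {\it conformal density of dimension $s$} is a family of non-zero finite measures $\mu_p$ on $\PP$, for $p\in\HH$, with
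\[\gamma_*\mu_p=\mu_{\gamma p}\quad(\gamma\in\Gamma),\qquad \frac{d\mu_p}{d\mu_{p'}}=\Big(\frac{P(p,\cdot)}{P(p',\cdot)}\Big)^s.\]
A {\it Schottky group} is a finitely generated, free, purely loxodromic Kleinian group with $\Omega\neq\emptyset$. By \cite{Ma} this agrees with the definition by Jordan curves. The group is {\it classical} if these curves can be taken to be circles. For a Schottky group, $\Omega$ is connected, $\Lambda$ has area zero and $(\HH\cup\Omega)/\Gamma$ is a compact handlebody with boundary $\Omega/\Gamma$.

\begin{facts}\label{facts}
The following results are used without proof.

(1). For a Schottky group, $\delta(\Gamma)$ is the Hausdorff dimension of $\Lambda$, the Poincar\'e series diverges at $s=\delta(\Gamma)$, and there is a conformal density of dimension $\delta(\Gamma)$ with support $\Lambda$, the {\it Patterson--Sullivan density} \cite{Su1}.

(2). If a non-elementary Kleinian group has a conformal density of dimension $s$, then its exponent is at most $s$ \cite{Su1}. A Fuchsian group of finite coarea has exponent $1$, and each of its conformal densities of dimension $1$ is equivalent to arc length on the invariant circle \cite{Su2}.

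(3). Let $\Gamma$ be finitely generated and non-elementary, with $\Omega\neq\emptyset$ and $\Lambda$ connected. If $\delta(\Gamma)\leq1$, then $\Lambda$ is a circle. Indeed, $\Lambda$ has area zero by the solution of Ahlfors' measure conjecture \cite{Ca,Ag,CG}. By \cite{BJ}, its dimension then equals $\delta(\Gamma)$, and a connected limit set which is not a circle has dimension greater than $1$.
\end{facts}

\subsection{\rm The Thurston metric}
Let $\mathcal C\subset\HH$ be the convex hull of $\Lambda$ and let $\kappa\colon\HH\cup\Omega\to\mathcal C$ be the nearest point retraction. For $\zeta\in\Omega$, the point $\kappa\zeta$ is the one where $P(\cdot,\zeta)$ is maximal on $\mathcal C$. The {\it Thurston metric} on $\Omega$ has density $\tau(\zeta)=P(\kappa\zeta,\zeta)$. It is invariant under $\Gamma$ and it decreases when $\Lambda$ is made smaller. The hyperbolic metric of a surface $U$ is denoted by $\rho_U$.

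\begin{lemma}\label{hull}
{\rm(1).} The map $\kappa\colon(\Omega,\tau)\to\HH$ is $1$-Lipschitz. One has $\rho_\Omega\leq\tau$, and $\tau\leq2\rho_U$ on every simply connected domain $U\subset\Omega$.

{\rm(2).} Let $\zeta\in\Omega$. In the visual metric of $\kappa\zeta$, the distance from $\zeta$ to $\Lambda$ is at least $\pi/2$. Further,
\[P(p,\zeta)\leq2\,\tau(\zeta)\,e^{-d(p,\kappa\zeta)}\quad\mbox{for all }p\in\mathcal C.\]

{\rm(3).} Let $p\in\mathcal C$ and let $R\subset\Omega$ be a Borel set with $d(\kappa\zeta,p)\leq\ell$ for all $\zeta\in R$. Then $\nu_o(R)\leq C(\ell)\,e^{-2d(\kappa o,p)}$ for every $o\in\HH$, where $C(\ell)$ depends only on $\ell$.
\end{lemma}

\begin{proof}
Statement (1) is standard, see \cite{EMM,BC}.

(2). Normalize by $\zeta=\infty$ and $\kappa\zeta=(0,1)$. Then $\mathcal C$ lies under the unit hemisphere, which gives the first claim. For $p=(z,t)\in\mathcal C$ one has $P(p,\zeta)/\tau(\zeta)=t$ and $\cosh d(p,\kappa\zeta)=(|z|^2+t^2+1)/2t\leq1/t$.

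(3). Since $\nu_o(R)\leq1$, we may suppose that $d(\kappa o,p)\geq\ell+10$. For $\zeta\in R$, the broken geodesic $o,\kappa o,\kappa\zeta,\zeta$ has angles at least $\pi/2$ and a middle segment of length at least $10$. Hence the ray from $o$ to $\zeta$ passes within a universally bounded distance of $\kappa\zeta$. Thus $R$ lies in the shadow, seen from $o$, of a ball around $p$ whose radius depends only on $\ell$. This shadow has measure at most $C(\ell)e^{-2d(o,p)}$, and $d(o,p)\geq d(\kappa o,p)$.
\end{proof}

\subsection{\rm Essential loops and caps}
Let $\varpi\colon\Omega\to X=\Omega/\Gamma$ be a Schottky uniformization. A loop in $X$ will be called {\it essential} if its lifts to $\Omega$ are not closed. Since $\Omega$ is planar, one has:
\begin{equation}\label{planar}
\mbox{of two simple loops which meet once, transversally, at least one is essential.}
\end{equation}

Let $T_1,\dots,T_m\subset X$ be disjoint compact subsurfaces, each bounded by one smooth curve which is not essential. Let $X^\circ$ be the complement of their interiors, and suppose that it has genus at least $2$. Choose a component $\Omega^\circ$ of $\varpi^{-1}(X^\circ)$ and let $\Gamma_0\subset\Gamma$ be its stabilizer. Each boundary curve of the surface $\Omega^\circ$ is a Jordan curve. The closed disk which it bounds on the side opposite to $\Omega^\circ$ is called a {\it cap}. The caps are pairwise disjoint.

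\begin{lemma}\label{cap}
$\Gamma_0$ is a Schottky group with $\delta(\Gamma_0)\leq\delta(\Gamma)$. Its set of ordinary points is the union $\Omega_0$ of $\Omega^\circ$ and the caps. The curve $X_0=\Omega_0/\Gamma_0$ is the union of $X^\circ$ and $m$ disks.
\end{lemma}

\begin{proof}
The group $\Gamma_0$ is a quotient of $\pi_1(X^\circ)$. So it is finitely generated, and hence a Schottky group. It permutes the caps freely with $m$ orbits, and acts properly discontinuously on the open set $\Omega_0$. The quotient is $X^\circ$ with $m$ disks attached. It is compact and open in the connected surface uniformized by $\Gamma_0$, and therefore equal to that surface.
\end{proof}

\section{\rm The curves $X(n,r,S)$}\label{S3}

\subsection{\rm Construction}
Let $n\geq3$. Gluing two squares $[0,n]^2$ along their boundaries produces a flat sphere $Q$, tiled by $2n^2$ unit squares. Let $\mathcal Q$ denote the set of these unit squares. On each of the two faces of $Q$ take a holomorphic flat coordinate $\xi$ with real axis parallel to a side. On a unit square with centre $\xi_0$ put $u=3(\xi-\xi_0)$.

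Take two copies $Q^\pm$ of $Q$. In each unit square remove the disks $|u^\pm|\leq10^{-4}$ and identify the annuli $10^{-4}<|u^\pm|<1$ by $u^+u^-=10^{-4}$. These annuli are called {\it tubes}. The result is a curve $Y$ of genus $2n^2-1$. The involution which exchanges $Q^+$ and $Q^-$ has $4n^2$ fixed points, namely the points $u^+=\pm1/100$ of the tubes. Around these we use the coordinate $z=\log(\pm100u^+)$. The disks $|z|<1$ are disjoint, and the involution acts on them by $z\mapsto-z$.

Put $E=\CC/(\ZZ+(\frac14+2i)\ZZ)$. Its $j$-invariant is not real, so that
\begin{equation}\label{chiral}
E\mbox{ is not isomorphic to its complex conjugate }\overline E.
\end{equation}
Let $w$ be three times the flat coordinate of $E$ around $0$.

Let $S$ be a set of fixed points on $Y$ which contains the point $u^+=1/100$ of every tube, and let $0<r<1/10$. For each $v\in S$ take a copy of $E$, remove the disks $|z|\leq r$ and $|w|\leq r$, and identify the annuli $r<|z|<1$ and $r<|w|<1$ by $zw=r$. This defines the curve $X=X(n,r,S)$ of genus
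\begin{equation}\label{genus}
g=2n^2-1+\#S,\qquad 2n^2\leq\#S\leq4n^2.
\end{equation}

\noindent{\it Notation.} The {\it tail} $T_v$ is the part $E\setminus\{|w|<2r\}$ of $X$. Its boundary is the circle $|z|=1/2$, and the tail is called {\it essential} if this circle is essential. The annulus $2r\leq|z|\leq1/2$ in $T_v$ is the {\it neck}. We write $Y^\flat\subset X$ for the complement in $Y$ of the disks $|z|<1/2$ around all fixed points.

The part of $Y^\flat$ lying over a unit square is a bordered surface which does not depend on the square, nor on $n,r,S$. Fix a conformal metric on it which equals the flat metric outside the tube. This defines a metric $\sigma$ on $Y^\flat$. The interior of the part of $Y^\flat$ over a horizontal row of three squares in one face is a fixed Riemann surface $W$ of genus $2$. Fix two simple loops $\alpha,\beta$ in $W$ which meet once, transversally, in a base point. Every point of $Y^\flat$ is at bounded $\sigma$-distance from the base point of a copy of $W$.

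\begin{proposition}\label{classical}
The curve $X(n,r,S)$ is hyperelliptic and is uniformized by a classical Schottky group.
\end{proposition}

\begin{proof}
The involution of $Y$ and the maps $-1$ on the copies of $E$ glue to an involution of $X$ with $4n^2+2\#S=2g+2$ fixed points. Thus $X$ is hyperelliptic.

Consider the annulus $1/30<|u^+|<1$ in every tube but one, and in every tail the cylinder where the imaginary part of the flat coordinate lies between $1/3$ and $5/3$. These $g$ annuli are disjoint and have connected complement. By the retrosection theorem there is a Schottky uniformization in which each of them lifts homeomorphically. Each annulus is isomorphic to $\{1<|\zeta|<R\}$ for some $R>e^\pi$. By Teichm\"uller's theorem on ring domains \cite[Chapter~4]{Ah}, a lift of it contains a circle which separates its two complementary components. Cut $X$ along the images of these $g$ circles. The result lifts to a fundamental domain bounded by $2g$ disjoint circles.
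\end{proof}

\subsection{\rm Lengths}
Let $\Gamma$ be {\it any} Schottky group uniformizing $X(n,r,S)$. Apply Lemma~\ref{cap} to the set of all tails which are not essential. This gives $\Gamma_0,\Omega_0,X_0$, and we write $\Lambda_0,\kappa_0,\tau_0$ for the associated objects. One has $\tau_0\leq\tau$ on $X^\circ$. The surface $X_0$ is the union of $Y^\flat$, the essential tails, and a number of disks bounded by circles $|z|=1/2$.

\begin{lemma}\label{length}
There is a constant $L$, independent of $n,r,S$ and $\Gamma$, with the following properties.

{\rm(1).} One has $\tau\leq L\sigma$ on $Y^\flat$ and $\tau\leq L|dz|/|z|$ on the necks. On the rest of a tail, $\tau$ is at most $L$ times the flat metric.

{\rm(2).} Every lift to $\Omega_0$ of one of the above disks of $X_0$ has $\tau_0$-diameter at most $L$.

{\rm(3).} In the neck of an essential tail, a circle $|z|=\mbox{constant}$ has $\tau$-length at most
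\[L/\min(\log|1/z|,\log|1/w|).\]

{\rm(4).} Through every point of $X_0$ passes an essential loop of $\tau_0$-length at most $L$.
\end{lemma}

\begin{proof}
An embedded disk in $X$ lifts homeomorphically, so (1) follows from $\tau\leq2\rho_U$.

For (2), let $U$ be the union of the disk and the annulus $1/2<|z|<1$. This annulus has a fixed modulus. By Gr\"otzsch's theorem \cite[Chapter~4]{Ah} the disk has bounded diameter for $\rho_U$.

For (3), the annulus $A=\{r<|z|<1\}$ lifts to a simply connected domain, since $\Gamma$ has no torsion. Thus $\tau\leq2\rho_A$. The explicit formula for $\rho_A$ shows that the circle has $\rho_A$-length at most $\pi^2/\min(\log|1/z|,\log|1/w|)$.

For a point in a neck, (4) follows from (3). Any other point of an essential tail is at bounded distance from the neck. A point of $Y^\flat$ or of one of the disks is at bounded distance from the base point of a copy of $W$, and one of $\alpha,\beta$ is essential by \eqref{planar}.
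\end{proof}

\section{\rm Essential tails}\label{S4}

\begin{proposition}\label{compress}
There is $r_0>0$ with the following property. If $r\leq r_0$ and $X(n,r,S)$ is uniformized by a Schottky group $\Gamma$ with $\delta(\Gamma)\leq1$, then no tail is essential. The number $r_0$ does not depend on $n$ and $S$.
\end{proposition}

\begin{proof}
Suppose that there is a sequence of counterexamples with parameters $r_j\to0$. In each of them replace the tails which are not essential by disks. This gives Schottky uniformizations $\varpi_j\colon\Omega_j\to X_j=\Omega_j/\Gamma_j$ with $\delta_j:=\delta(\Gamma_j)\leq1$, to which Lemma~\ref{length} applies. Write $\Lambda_j,\kappa_j,\tau_j$ for the associated objects. We pass to subsequences without further notice.

\medskip
\noindent{\it First step: the limit at an essential tail is Fuchsian.}
Write $E\setminus\{0\}=\DD/H$, where $\DD$ is the unit disk and $H$ is a Fuchsian group, free of rank two. Let $\DD_j\subset\DD$ be the preimage of $E\setminus\{|w|\leq r_j\}$. These domains are simply connected and exhaust $\DD$. The choice of an essential tail of $X_j$ gives a holomorphic map $\phi_j\colon\DD_j\to\Omega_j$, equivariant for a homomorphism $H\to\Gamma_j$.

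The commutator of two generators of $H$ has a non-trivial image. Hence the image of $H$, being a subgroup of a free group, is free of rank two. Since free groups of finite rank are Hopfian, $H\to\Gamma_j$ is injective. Therefore $\phi_j$ is injective. Conjugate $\Gamma_j$ such that $\phi_j(\zeta)=\zeta+O(\zeta^3)$. By the compactness of normalized univalent maps, the $\phi_j$ converge to a univalent map $\phi\colon\DD\to\PP$. The homomorphisms converge to an isomorphism of $H$ with a Kleinian group $H'=\phi H\phi^{-1}$.

We may suppose that the $\Gamma_j$ converge geometrically to a closed group $\Gamma_\infty\supset H'$. This means that $\Gamma_\infty$ contains all limits of subsequences $\gamma_j\in\Gamma_j$, and that each of its elements is the limit of a full sequence. Put $o=(0,1)\in\HH$ and let $\mu_j$ be the Patterson--Sullivan measure of $\Gamma_j$ at $o$, normalized to have mass $1$. The $\mu_j$ converge weakly to a probability measure $\mu$. It defines a conformal density for $\Gamma_\infty$ of dimension $s=\lim\delta_j\leq1$. By Facts~\ref{facts}(2), $\delta(H')\leq1$.

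Let $\Delta$ be the component of the set of ordinary points of $H'$ which contains $\phi(\DD)$. The surface $\Delta/H'$ contains $E\setminus\{0\}$. It is not equal to $E$, because $H'$ is not abelian. Thus $\Delta=\phi(\DD)$, and the limit set $\partial\Delta$ of $H'$ is connected. By Facts~\ref{facts}(3) it is a circle. So $\phi$ is a M\"obius transformation, and the normalization shows that $\phi$ is the identity and $H'=H$. By Facts~\ref{facts}(2), $s=1$ and $\mu$ is equivalent to arc length on $\partial\DD$. In particular $\Gamma_\infty$ preserves $\partial\DD$.

Let $\DD^-$ denote the exterior of the unit disk in $\PP$. We record three consequences.
\begin{itemize}
\item[(a)] Every point of $\partial\DD$ is a limit of points of $\Lambda_j$.
\item[(b)] The stabilizer of $\DD$, and hence of $\DD^-$, in $\Gamma_\infty$ is $H$.
\item[(c)] If elements $\gamma_j\in\Gamma_j\setminus\{1\}$ converge to $\gamma$, then $\gamma$ has no fixed point in $\HH\cup\DD^-$.
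\end{itemize}
Statement (a) holds since the fixed points of the hyperbolic elements of $H$ are dense in $\partial\DD$. For (b), let $\gamma=\lim\gamma_j$ preserve $\DD$ and let $\zeta\in\DD$. By Hurwitz's theorem there are $\zeta_j\to\gamma\zeta$ with $\phi_j(\zeta_j)=\gamma_j\phi_j(\zeta)$. As the tail is embedded in $X_j$, one has $\zeta_j\in H\zeta$. Hence $\gamma\zeta\in H\zeta$ for all $\zeta$, and $\gamma\in H$. If $\gamma=1$, the same argument gives $\zeta_j=\zeta$ and so $\gamma_j=1$ for large $j$. In the situation of (c) it follows that $\gamma^2=\lim\gamma_j^2$ is a non-trivial element of $H$. Its fixed points lie on $\partial\DD$.

\medskip
\noindent{\it Second step: there are points $\zeta_j\in\Omega_j$, converging to a point of $\DD^-$, such that the sequence $\kappa_j\zeta_j$ is bounded.}
For $\gamma\in\Gamma_j$ put $D_\gamma=d(o,\gamma o)$. The derivative of $\gamma$ in the visual metric of $o$ is $|\gamma'(\zeta)|=P(\gamma^{-1}o,\zeta)/P(o,\zeta)$. With $L$ as in Lemma~\ref{length}, put $\lambda=2e^{L+2}$ and
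\[B_\gamma=\{\zeta\in\PP\mid|\gamma'(\zeta)|\geq1/\lambda\}.\]

Suppose that $D_\gamma$ is large. By \eqref{poisson}, both $B_\gamma$ and the complement of $\gamma B_\gamma$ are round disks of $\nu_o$-measure at most $2\lambda e^{-D_\gamma}$. Fix closed round disks $K,K'\subset\DD^-$, with $K$ in the interior of $K'$. Since $\mu$ has no atoms, there is a number $D$ such that, for large $j$ and all $\gamma\in\Gamma_j$ with $D_\gamma>D$, one has $\mu_j(\gamma B_\gamma)\geq1/2$, and moreover $B_\gamma\subset K'$ if $B_\gamma$ meets $K$. For these $\gamma$, the inequality $\delta_j\leq1$ gives
\[\mu_j(B_\gamma)\geq e^{-\delta_jD_\gamma}\mu_j(\gamma B_\gamma)\geq\tfrac12e^{-D_\gamma}\geq\frac{\nu_o(B_\gamma)}{4\lambda}.\]
Apply Vitali's covering lemma to the disks $B_\gamma$ with $D_\gamma>D$ which meet $K$. Their union has $\nu_o$-measure at most $100\lambda\,\mu_j(K')$. This tends to $0$, because $\mu(K')=0$. Thus, for large $j$, there is a point $\zeta_j\in K\cap\Omega_j$ outside this union. Let $\zeta_\infty\in K$ be the limit of these points.

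By Lemma~\ref{length}(4) and Lemma~\ref{hull}(1), there is $\gamma_j\in\Gamma_j\setminus\{1\}$ which moves $p_j:=\kappa_j\zeta_j$ over a distance at most $L$. By (a), the point $o$ is within distance $1$ of the convex hull of $\Lambda_j$. Now \eqref{poisson} and Lemma~\ref{hull}(2) yield
\[P(o,\zeta_j)\leq2e^2\tau_j(\zeta_j)e^{-d(o,p_j)},\qquad P(\gamma_j^{-1}o,\zeta_j)\geq\tau_j(\zeta_j)e^{-d(o,p_j)-L}.\]
So $\zeta_j\in B_{\gamma_j}$, and therefore $D_{\gamma_j}\leq D$. Hence the $\gamma_j$ converge to some $\gamma$.

Suppose that $d(o,p_j)\to\infty$. Since $P(p_j,\zeta_j)\geq e^{-1}P(o,\zeta_j)$, formula \eqref{poisson} shows that $p_j\to\zeta_\infty$. Then $\gamma$ fixes $\zeta_\infty$, in contradiction with (c). This finishes the second step.

\medskip
\noindent{\it Third step: the mirror image.}
Put $x_j=\varpi_j(\zeta_j)$. If $x_j$ lies in a neck, then its coordinates $z$ and $w$ cannot both tend to $0$. Otherwise Lemma~\ref{length}(3) would produce non-trivial elements of $\Gamma_j$ whose limit fixes $\lim p_j$, contradicting (c). By Lemma~\ref{length}(1),(2), it follows that $x_j$ is joined by a path of bounded $\tau_j$-length either to the base point of a copy of $W$, or to the point $w=1/2$ of a tail. Put $V=W$ in the first case and $V=E\setminus\{0\}$ in the second case.

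Lift this path, starting at $\zeta_j$. Along the lift $\kappa_j$ is bounded. By Lemma~\ref{hull}(2), the lift keeps a distance from $\Lambda_j$ which is bounded from below in the visual metric of $o$. By (a), its end point therefore stays in a compact subset of $\DD^-$.

Starting at this end point, lift the copy of $W$, respectively the tail. One obtains holomorphic maps $\psi_j$ to $\Omega_j$, defined on domains which exhaust the universal covering $\widetilde V$ of $V$, and equivariant for homomorphisms $\chi_j\colon\pi_1(V)\to\Gamma_j$. By (a) and Montel's theorem, the $\psi_j$ converge to a map $\psi\colon\widetilde V\to\PP$ which takes a value in $\DD^-$. Every fixed loop in $V$ has bounded $\tau_j$-length. Hence the $\chi_j$ converge to a homomorphism $\chi\colon\pi_1(V)\to\Gamma_\infty$, for which $\psi$ is equivariant.

By \eqref{planar}, some fixed loop in $V$ is essential for all $j$. So (c) shows that $\psi$ is not constant. By (a) and Hurwitz's theorem, $\psi$ omits $\partial\DD$. Thus $\psi(\widetilde V)\subset\DD^-$, and by (b) the image of $\chi$ lies in $H$. We obtain a holomorphic map
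\[V\longrightarrow\DD^-/H\cong\overline E\setminus\{0\}.\]
This map is injective. Indeed, suppose that $\psi(v)=\gamma\psi(v')$ with $\gamma\in H$, and write $\gamma=\lim\gamma_j$ with $\gamma_j\in\Gamma_j$. By Hurwitz's theorem there are $v_j\to v$ with $\psi_j(v_j)=\gamma_j\psi_j(v')$. Then $v_j$ and $v'$ have the same image in $X_j$, hence in $V$. The same then holds for $v$ and $v'$.

The surface $W$ has genus $2$ and does not embed in a torus. An embedding of $E\setminus\{0\}$ in $\overline E$ extends to an isomorphism $E\to\overline E$, which is excluded by \eqref{chiral}. Both cases lead to a contradiction.
\end{proof}

\section{\rm A matrix of Poincar\'e series}\label{S5}

In this section and the next one, $r\leq r_0$ and $X=X(n,r,S)$ is uniformized by a Schottky group $\Gamma$ with $\delta(\Gamma)\leq1$. By Proposition~\ref{compress}, all tails are replaced by disks in $X_0=\Omega_0/\Gamma_0$. The word ``bounded'' and the constants $C_1,C_2,\dots$ refer to bounds which are independent of $n,r,S$ and $\Gamma$.

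For a square $q\in\mathcal Q$, let $T_q$ be the tail at the point $u^+=1/100$ of its tube. Let $\{D_a\}_{a\in\mathcal A}$ be the caps which correspond to these tails. The group $\Gamma_0$ acts freely on $\mathcal A$ with quotient $\mathcal Q$. We write $a\mapsto q(a)$ for the quotient map. Let $\zeta_a\in\partial D_a$ be the point lying over $z=1/2$, and put $p_a=\kappa_0\zeta_a$. Define
\[G_{q,q'}=\sum_{b\in\mathcal A,\ q(b)=q'}e^{-d(p_a,p_b)},\quad\mbox{where }q(a)=q.\]
This does not depend on the choice of $a$, and $G_{q,q'}=G_{q',q}$. The norm $\|\cdot\|$ will be the Euclidean norm on $\RR^{\mathcal Q}$, or the corresponding operator norm.

\begin{lemma}\label{return}
For each $a\in\mathcal A$ there is $\gamma_a\in\Gamma$ with $\gamma_a(\PP\setminus D_a)\subset D_a$ and $d(p_a,\gamma_ap_a)\leq\ell(r)$. Here $\ell(r)$ depends only on $r$.
\end{lemma}

\begin{proof}
We first show that $d(p_a,\kappa\zeta_a)$ is bounded. Take a copy of $W$ which lies over a row containing $q(a)$. The loops $\alpha,\beta$ cross once in $X_0$. By the collar lemma one of them has hyperbolic length at least $1$, and so $\tau_0$-length at least $1$. Its $\sigma$-length is fixed and $\tau\leq L\sigma$. Hence this loop contains a point where $\tau/\tau_0$ is bounded. Join the point $z=1/2$ of $\partial T_{q(a)}$ to it by a path of bounded length in $Y^\flat$, and lift this to a path from $\zeta_a$ to a point $\zeta\in\Omega^\circ$.

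Since $\Lambda_0\subset\Lambda$, the point $\kappa_0\zeta$ lies in the convex hull of $\Lambda$. Lemma~\ref{hull}(2) gives
\[\tau_0(\zeta)=P(\kappa_0\zeta,\zeta)\leq2\tau(\zeta)e^{-d(\kappa_0\zeta,\kappa\zeta)}.\]
Thus $d(\kappa_0\zeta,\kappa\zeta)$ is bounded. By Lemma~\ref{hull}(1), the same holds for $d(\kappa_0\zeta_a,\kappa\zeta_a)$.

By \eqref{planar} and Lemma~\ref{length}(1), the tail $T_{q(a)}$ contains an essential loop, based at $z=1/2$, of $\tau$-length at most $C_1\log(1/r)$. Its lift at $\zeta_a$ defines an element $\gamma_a\in\Gamma\setminus\{1\}$, and the estimate for $d(p_a,\gamma_ap_a)$ follows.

Let $\widetilde T\subset D_a$ be the component of $\varpi^{-1}(T_{q(a)})$ which contains $\partial D_a$. The element $\gamma_a$ preserves $\widetilde T$ and maps $\partial D_a$ to another boundary curve of $\widetilde T$. It maps $\PP\setminus D_a$ to that side of this curve which does not meet $\widetilde T$. This side is contained in $D_a$.
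\end{proof}

\begin{proposition}\label{upper}
The entries of $G$ are finite and $\|G\|\leq1+e^{\ell(r)}$. Moreover $\delta(\Gamma_0)<1$.
\end{proposition}

\begin{proof}
Let $\{\mu_p\}$ be the Patterson--Sullivan density of the large group $\Gamma$. The number $\mu_{p_a}(D_a)$ depends only on $q(a)$ and is denoted by $m_{q(a)}$. It is positive, since the interior of $D_a$ contains a fixed point of $\gamma_a$. From $\delta(\Gamma)\leq1$ and \eqref{poisson} one obtains $\mu_p\geq e^{-d(p,p')}\mu_{p'}$ for all $p,p'$. The caps are disjoint, so Lemma~\ref{return} yields
\[m_{q(a)}\geq\mu_{\gamma_a^{-1}p_a}(\PP\setminus D_a)\geq e^{-\ell(r)}\sum_{b\neq a}\mu_{p_a}(D_b)\geq e^{-\ell(r)}\sum_{b\neq a}e^{-d(p_a,p_b)}m_{q(b)}.\]
Thus $Gm\leq(1+e^{\ell(r)})m$ holds in every coordinate. As $G$ is symmetric with non-negative entries and $m$ is positive, Schur's test gives the bound for $\|G\|$.

A diagonal entry of $G$ is the Poincar\'e series of $\Gamma_0$ at $s=1$. By Facts~\ref{facts}(1) its convergence implies $\delta(\Gamma_0)<1$.
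\end{proof}

\section{\rm The map of degree two}\label{S6}

\subsection{\rm Cells}
The part of $X_0$ lying over a square $q$ consists of two squares joined by a tube, with the two disks in the tube included. It is an annulus. Cut it along a fixed arc in $Y^\flat$ to make it simply connected. For $q(a)=q$, let $R_a\subset\Omega_0$ be the lift which contains $\zeta_a$. Up to a set of area zero, the {\it cells} $R_a$ form a partition of $\PP$.

By Lemma~\ref{length}(1),(2) and Lemma~\ref{hull}(1), the set $\kappa_0(R_a)$ is within bounded distance of $p_a$. So Lemma~\ref{hull}(3) gives
\begin{equation}\label{cell}
\nu_o(R_a)^{1/2}\leq C_2\,e^{-d(\kappa_0o,\,p_a)}\quad\mbox{for all }o\in\HH,\ a\in\mathcal A.
\end{equation}
Let $\mathcal C_0$ denote the convex hull of $\Lambda_0$.

\begin{lemma}\label{centre}
There is a point $p\in\mathcal C_0$ with $\sum_{a\in\mathcal A}e^{-d(p,p_a)}\geq n/C_3$.
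\end{lemma}

\begin{proof}
Fix a Lipschitz map of the unit square to itself which is the identity on the boundary and constant on the disk $|u|\leq1$. Apply it to all squares of $Q$, scale by $1/n$, and compose with a fixed bi-Lipschitz homeomorphism from the doubled unit square to the unit sphere $S^2\subset\RR^3$. This is a map $Q\to S^2$ of degree $1$ with Lipschitz constant $O(1/n)$. Use it on both $Q^+$ and $Q^-$, and extend it by a constant over each tube and the disks in that tube. The result is a Lipschitz map $h\colon X_0\to S^2$ of degree $2$. Its Dirichlet energy over each square is $O(1/n^2)$.

Let $F\colon\Omega_0\to S^2$ be the lift of $h$. The Poisson integral $o\mapsto\int F\,d\nu_o\in\RR^3$ is $\Gamma_0$-invariant and has boundary values $F$ on $\Omega_0$. It defines a continuous map from the handlebody $(\HH\cup\Omega_0)/\Gamma_0$ to $\RR^3$ which extends $h$. If this map had no zero, then $h$ would have degree $0$. Hence there is $o\in\HH$ with $\int F\,d\nu_o=0$. Put $p=\kappa_0o$.

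Give $\PP$ the visual metric of $o$. The Dirichlet energy is conformally invariant. Therefore the Cauchy--Schwarz inequality and \eqref{cell} give
\[\int_{\Omega_0}|\nabla F|\,d\nu_o\leq\sum_a\Big(\int_{R_a}|\nabla F|^2d\nu_o\Big)^{1/2}\nu_o(R_a)^{1/2}\leq\frac{C_4}n\sum_ae^{-d(p,p_a)}.\]
By Proposition~\ref{upper}, the last sum is finite and the compact set $\Lambda_0$ has length zero. So, in a chart, almost all lines parallel to a coordinate axis miss $\Lambda_0$, and $F$ belongs to the Sobolev space $W^{1,1}$ of the whole sphere. Since $F$ has mean $0$, Poincar\'e's inequality on the round sphere yields $1=\int|F|\,d\nu_o\leq C_5\int|\nabla F|\,d\nu_o$. This proves the lemma.
\end{proof}

\begin{lemma}\label{convolution}
For $p,p'\in\mathcal C_0$ one has
\[d(p,p')\,e^{-d(p,p')}\leq C_2^2\sum_{a\in\mathcal A}e^{-d(p,p_a)}e^{-d(p_a,p')}.\]
\end{lemma}

\begin{proof}
Put $D=d(p,p')$. Integrating \eqref{poisson}, one finds $\int(d\nu_p/d\nu_{p'})^{1/2}d\nu_{p'}=D/\sinh D\geq De^{-D}$. By the Cauchy--Schwarz inequality, the part of this integral over $R_a$ is at most $\nu_p(R_a)^{1/2}\nu_{p'}(R_a)^{1/2}$. Now apply \eqref{cell} twice.
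\end{proof}

\begin{proposition}\label{lower}
For every $B\geq1$ there is a number $n(B)$, depending only on $B$, such that $\|G\|\leq B$ implies $n\leq n(B)$.
\end{proposition}

\begin{proof}
Take $p$ as in Lemma~\ref{centre} and define $f\in\RR^{\mathcal Q}$ by $f_q=\sum_{q(a)=q}e^{-d(p,p_a)}$. For $k>0$ write $f=f^{\leq k}+f^{>k}$, where $f^{\leq k}$ collects the terms with $d(p,p_a)\leq k$.

Let $M$ be the number of these terms and let $I\subset\mathcal Q$ be the set of squares for which such a term occurs. For $q\in I$ one has $\sum_{q'\in I}G_{q,q'}\geq Me^{-2k}$. Evaluating the quadratic form $G$ on the characteristic function of $I$ gives $M\leq Be^{2k}$. Thus
\begin{equation}\label{near}
\|f^{\leq k}\|\leq\sum_qf^{\leq k}_q\leq Be^{2k}.
\end{equation}

Next, apply Lemma~\ref{convolution} with $p'=p_b$ and sum over all $b$ with a given $q(b)$. This gives $kf^{>k}\leq C_2^2\,Gf$ in every coordinate, and so
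\begin{equation}\label{far}
\|f^{>k}\|\leq\frac{C_2^2B}k\,\|f\|.
\end{equation}
For $k_0=2C_2^2B$, the two estimates imply $\|f\|\leq2Be^{2k_0}$. Since $\#\mathcal Q=2n^2$, Lemma~\ref{centre}, \eqref{near} and \eqref{far} now yield, for every $k>0$,
\[\frac n{C_3}\leq\sum_qf_q\leq Be^{2k}+\sqrt2\,n\,\|f^{>k}\|\leq Be^{2k}+\frac{2\sqrt2\,C_2^2B^2e^{2k_0}}k\,n.\]
Choose $k$, depending only on $B$, such that the last term is at most $n/(2C_3)$. Then $n\leq2C_3Be^{2k}$.
\end{proof}

\subsection{\rm The main result}

\begin{theorem}\label{main}
For every $r\leq r_0$ there is a number $n_0(r)$ such that, for all $n>n_0(r)$ and all $S$, every Schottky group $\Gamma$ uniformizing $X(n,r,S)$ satisfies $\delta(\Gamma)>1$.

In particular, for every sufficiently large $g$ there is a hyperelliptic curve of genus $g$ which is uniformized by a classical Schottky group, and by no Schottky group whose limit set has Hausdorff dimension at most $1$.
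\end{theorem}

\begin{proof}
If $\delta(\Gamma)\leq1$, then Propositions~\ref{compress}, \ref{upper} and~\ref{lower} give $n\leq n_0(r):=n(1+e^{\ell(r)})$. By \eqref{genus}, the genus of $X(n,r,S)$ takes all values from $4n^2-1$ to $6n^2-1$ as $S$ varies. For $n>n_0(r)$ these intervals cover all large integers. Proposition~\ref{classical} finishes the proof.
\end{proof}

\begin{corollary}\label{diverge}
Let $\Omega/\Gamma$ be any Schottky uniformization of a curve as in Theorem~\ref{main}, normalized by $\infty\in\Omega$. Let $\zeta,a,b\in\Omega$ be such that $\zeta,a,b,\infty$ have distinct orbits. Then none of
\[\sum_{\gamma\in\Gamma}\gamma'(\zeta),\qquad\sum_{\gamma\in\Gamma}\Big(\frac1{\zeta-\gamma a}-\frac1{\zeta-\gamma b}\Big),\qquad\prod_{\gamma\in\Gamma}\frac{\zeta-\gamma a}{\zeta-\gamma b}\]
converges absolutely.
\end{corollary}

\begin{proof}
Fix $o\in\HH$. The numbers $|\gamma'(\zeta)|$ and $|\gamma a-\gamma b|=|a-b|\,|\gamma'(a)\gamma'(b)|^{1/2}$ are comparable to $e^{-d(o,\gamma o)}$, and the orbits of $a$ and $b$ are bounded. So in each case absolute convergence implies that the Poincar\'e series converges at $s=1$.
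\end{proof}

\begin{comments}
(1). Corollary~\ref{diverge} applies in particular to subgroups of index two in groups freely generated by involutions. Thus, for these curves, no pairing of the branch points and no choice of arcs makes the complex analogue of the theta products of \cite{GP} converge absolutely.

(2). Condition \eqref{chiral} is used only at the end of the proof of Proposition~\ref{compress}. Some condition of this kind is needed there. A curve which is the double of a bordered surface carrying tails has a Fuchsian Schottky uniformization, with $\delta<1$, in which each of these tails is essential and faces its mirror image.

(3). The number $r_0$ is obtained by a compactness argument, so the proof gives no explicit genus. It also gives no lower bound for $\delta(\Gamma)-1$. The question whether every hyperelliptic curve has a classical Schottky uniformization is not decided here.
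\end{comments}

\end{document}
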